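# Generic blowup for the complex-valued semilinear heat equation is of type II

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the generic blowup behaviour of complex-valued solutions of $u_t=\Delta u+u^p$, on $\mathbb R^n$ and on $\mathbb T^n$, for every $n\ge1$ and every integer $p\ge2$. There is an open set of initial data, dense among all data that blow up, on which the solution blows up at exactly one point, at the type II rate $(T-t)^{-2/(p-1)}$, with an explicit anisotropic profile. Consequently every type I blowup solution is unstable under complex perturbations. For the viscous Constantin–Lax–Majda equation, it follows that Schochet's profile is stable and generic.

## 1. Introduction

We study
$$u_t=\Delta u+u^p,\qquad u(x,t)\in\mathbb C,\quad x\in M,\quad p\in\{2,3,\dots\},\tag{1.1}$$
where $M=\mathbb R^n$ or $M=\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$. Blowup at time $T$ is of *type I* if $(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}$ stays bounded, and of *type II* otherwise.

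### Previous results

For real solutions, Bricmont–Kupiainen [BK] and Merle–Zaag [MZ] constructed a type I blowup that is stable under real perturbations. Herrero–Velázquez [HV] proved that it is generic among positive solutions in one dimension.

The complex equation has neither a comparison principle nor a decreasing energy. Guo, Ninomiya, Shimojo and Yanagida [GNSY] gave criteria for blowup and for global existence. Nouaili–Zaag [NZ] constructed non-real type I solutions for $p=2$, and Harada [Ha] classified a family of type I solutions for $n=1$, $p=2$. Duong [D1, D2] constructed type I solutions for all $n$ and $p$ and found the profile of the imaginary part. These constructions require tuning parameters in the data, and both [NZ] and [D1] conjecture that their solutions are unstable.

For $n=1$, $p=2$, equation (1.1) contains the viscous version of the Constantin–Lax–Majda vorticity model [CLM]. Sakajo [Sa] proved blowup for this model on the circle. On the line, Schochet [Sc] found a finite-dimensional family of rational solutions; they blow up at the rate $(T-t)^{-2}$, see [ALSS]. Lushnikov, Siegel, Silantyev and Ambrose [LSSA] observe numerically a stable collapse onto the same profile. The complex singularities of solutions were studied formally and numerically in [FKW].

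To my knowledge, no open set of complex data with a known blowup rate or profile had been found, for any $n$ and $p$. We find such a set and prove that it is dense among all blowing-up data.

### Results

Let $Y$ be the space of bounded uniformly continuous functions $M\to\mathbb C$, with the supremum norm $\|\cdot\|$. The phase space $X$ is any one of
$$Y,\qquad C_0(\mathbb R^n),\qquad H^m(M)\ \ (m>n/2),\qquad H^m_+(M)\ \ (n=1,\ m>1/2).$$
The subscript $+$ means that the Fourier transform vanishes on $(-\infty,0]$. Let $T(f)$ be the lifespan of the solution with datum $f$, and put
$$\mathcal B=\{f\in X:T(f)<\infty\},\qquad a=\frac2{p-1}.$$

**Definition 1.1.** A solution has *polar blowup* at $(x_*,T)$ if it is bounded on $[0,T)$ outside each neighbourhood of $x_*$ and, as $(x,t)\to(x_*,T)$ with $t<T$,
$$u(x,t)=\frac{c\,\big(1+O(|x-x_*|+T-t)\big)}{\big[\,e\cdot(x-x_*)+\mu\,(T-t)+q(\pi(x-x_*))\,\big]^{a}}.\tag{1.2}$$
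Here $c^{p-1}=-a(a+1)$, $e$ is a real unit vector, $\pi$ is the orthogonal projection onto $e^\perp$, $\operatorname{Im}\mu>0$, and $q$ is a complex quadratic form on $e^\perp$ with $\operatorname{Im}q$ positive definite. The bracket lies in the upper half-plane, and the principal power is used.

In particular $\|u(t)\|\sim|c|\,(\operatorname{Im}\mu)^{-a}(T-t)^{-2/(p-1)}$, and the real and imaginary parts both blow up at this rate. The peak has width $T-t$ in the direction $e$ and width $\sqrt{T-t}$ in the other directions.

**Theorem 1.2.** *For every $n\ge1$, every integer $p\ge2$ and every $X$ as above, there is a set $\mathcal G\subset\mathcal B$ with the following properties.*

1. *Every solution with datum in $\mathcal G$ has polar blowup.*
2. *$\mathcal G$ is open in $X$, even for the supremum norm. The blowup time and the blowup point are real-analytic on $\mathcal G$.*
3. *For every $f\in\mathcal B$ and $\varepsilon>0$ there is $\tilde f\in\mathcal G$ with $\|\tilde f-f\|_X<\varepsilon$ and $|T(\tilde f)-T(f)|<\varepsilon$.*

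Thus $\mathcal B\setminus\mathcal G$ lies in the boundary of the open set $\mathcal G$, which gives the following.

**Corollary 1.3.** *Outside a closed nowhere dense set of data, every solution is global or has polar blowup. The data with type I blowup are nowhere dense, and each of them is a limit of data with stable type II blowup.*

This proves the instability conjectured in [NZ] and [D1], whose data belong to $Y$. It also applies to every real-valued blowup solution, since polar blowup is never real-valued.

Let $\mathsf H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}k$. The map $\omega\mapsto u=\frac12(\mathsf H\omega-i\omega)$ is an isomorphism from the real functions in $H^m(M)$, with zero mean if $M=\mathbb T$, onto $H^m_+(M)$. It transforms
$$\omega_t=\omega_{xx}+\omega\,\mathsf H\omega\tag{1.3}$$
into (1.1) with $p=2$. Since $c=-6$ and $\omega=-2\operatorname{Im}u$, we obtain:

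**Corollary 1.4.** *Consider (1.3) in $H^m$, $m>1/2$, on the line, or on the circle with zero mean. There is an open set of data, dense among all blowing-up data, for which blowup occurs at one point $x_*$ and, uniformly in $x$,*
$$\omega(x,t)=-\frac{1}{(T-t)^2}\,\frac{24\,b\,\rho}{(\rho^2+b^2)^2}+O\Big(\frac1{T-t}\Big),\qquad\rho=\frac{x-x_*}{T-t}+b',$$
*with constants $b>0$ and $b'\in\mathbb R$. On the circle we take $|x-x_*|\le\pi$.*

This is Schochet's profile.

### Method

We continue the solution to complex space and time, and treat the lifespan as a function of imaginary translations of the datum. This function is only known to be lower semicontinuous. That is enough to touch its graph from below by a paraboloid with nonzero spatial slope (§3).

At such a contact point the rescaled domains of holomorphy converge to a half-space. A Liouville theorem then identifies all blowup limits. A singular Cauchy–Kovalevskaya problem shows that the singular set is locally a complex hypersurface, depending holomorphically on the datum (§§4–5). A further perturbation makes this hypersurface meet real space at a single nondegenerate point (§§6–7).

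Several ingredients have earlier sources. Continuation in complex time goes back to Masuda [Ma], and Lemma 2.1 uses the parameter trick of Angenent [An]. Lemma 2.2 is a point-selection argument of the kind used in [PQS]. Singular hypersurfaces and their stability were studied for wave equations by Fuchsian methods in [KL, Ki]. The weighted norm in §4 follows Nagumo and Walter [Wa].

## 2. Holomorphic solutions

We regard functions on $\mathbb T^n$ as periodic functions on $\mathbb R^n$. Write $S_tf$ for the solution with datum $f$. We use the following standard consequences of the contraction principle.

The function $T$ is lower semicontinuous, $S_t$ is holomorphic on $\{T>t\}$, and $S_tf\to f$ in $X$ as $t\to0$. The lifespan is the same in $X$ and in $Y$, because $\|f^p\|_X\le C\|f\|^{p-1}\|f\|_X$. If $T=T(f)<\infty$, then
$$\|S_tf\|\ge\big((p-1)(T-t)\big)^{-1/(p-1)}.\tag{2.1}$$

For $M=\mathbb R^n$, equation (1.1) is also well posed in the quotient algebra $Y/C_0$, whose norm is $\|f\|_*=\limsup_{|x|\to\infty}|f(x)|$. Let $T_\infty(f)\ge T(f)$ be the lifespan there. It is lower semicontinuous, depends only on $f$ modulo $C_0$, and is infinite on $C_0$. If $T(f)<T_\infty(f)$, continuous dependence gives $C,\varepsilon>0$ such that
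$$\|S_t\tilde f\|_*\le C\quad\text{whenever }\|\tilde f-f\|<\varepsilon,\quad t<\min\big(T(\tilde f),T(f)+\varepsilon\big).\tag{2.2}$$
For $M=\mathbb T^n$ we set $T_\infty=\infty$.

Write $z=x+iy\in\mathbb C^n$ and $\tau=t+i\sigma\in\mathbb C$. Dot products are bilinear. For an open set $O\subset\mathbb R^n\times\mathbb C$, a *solution over $O$* is a holomorphic solution of (1.1) on the tube $\{(z,\tau):(y,\tau)\in O\}$ that is bounded over each compact subset of $O$, and periodic if $M=\mathbb T^n$. We put $u_{y,\tau}=u(\cdot+iy,\tau)\in Y$.

We call $f\in X$ *analytic* if $f=u_{0,0}$ for a solution over some $O_\delta=\{|y|,|t|,|\sigma|<\delta\}$ such that $(y,\tau)\mapsto u_{y,\tau}$ is continuous into $X$.

**Lemma 2.1.**

(a) *If $f\in X$, then $S_tf$ is analytic for all small $t>0$.*

(b) *A solution $u$ over $O_\delta$ extends to a solution over $\{|y|,|\sigma|<\delta,\ -\delta<t<T(u_{y,i\sigma})\}$.*

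(c) *Let $u$ be a solution over a convex open set $O\ni(0,0)$. Let $O'\Subset O\cap\{t>0\}$ be convex and open, and let it meet $\{y=0,\sigma=0\}$. For small $h\in Y$ there is a solution $u^h$ over $O'$ with $u^h_{0,t}=S_t(u_{0,0}+h)$ whenever $(0,t)\in O'$. It depends holomorphically on $h$ in the supremum norm, and $u^0=u$. If $h\in C_0$, then $u^h_{y,\tau}-u_{y,\tau}\in C_0$.*

*Proof.* For $\operatorname{Re}\lambda>0$ and $\zeta\in\mathbb C^n$, consider
$$U_s=\lambda\Delta U+\zeta\cdot\nabla U+\lambda U^p,\qquad x\in\mathbb R^n,\quad0\le s\le1.\tag{2.3}$$
Its linear propagator is convolution with $(4\pi\lambda s)^{-n/2}e^{-(x+s\zeta)\cdot(x+s\zeta)/(4\lambda s)}$. This kernel is holomorphic in $(\lambda,\zeta)$ and has $L^1$ norm
$$(|\lambda|/\operatorname{Re}\lambda)^{n/2}\exp\big(s|\operatorname{Im}\zeta|^2/(4\operatorname{Re}\lambda)\big).$$

Suppose that (2.3), with a fixed datum $f$, has solutions $U_{\lambda,\zeta}$ holomorphic in $(\lambda,\zeta)$, for $(\operatorname{Im}\zeta,\lambda)$ in a convex open set meeting $\{y=0,\sigma=0\}$. Set $u(\zeta,\lambda)=U_{\lambda,\zeta}(0,1)$. By uniqueness, $u(\cdot+\zeta,\lambda)=U_{\lambda,\zeta}(\cdot,1)$, and $u(\zeta,\lambda)=S_\lambda f(\zeta)$ for real $\zeta,\lambda$. By the identity theorem, $u$ solves (1.1).

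For (a), fix a small $t_0>0$. Picard iteration for (2.3) converges in $X$, uniformly for $|\lambda-t_0|<t_0/2$ and $|\operatorname{Im}\zeta|^2<t_0$. The iterates are holomorphic in the parameters, so the preceding paragraph applies.

For (c), the function $u(x+s\zeta,s\lambda)$ solves (2.3), and it is uniformly bounded for $(\operatorname{Im}\zeta,\lambda)\in O'$. Seek the solution with datum $u_{0,0}+h$ as this function plus a correction. For small $h$, Picard iteration for the correction converges uniformly, in a supremum norm with weight $e^{-\Lambda s}$ and $\Lambda$ large. The iterates are holomorphic in $(\lambda,\zeta,h)$. They lie in the ideal $C_0$ if $h$ does.

For (b), define $u_{y,t+i\sigma}=S_tu_{y,i\sigma}$ for $t\ge0$. The stated domain is open by lower semicontinuity. Near a point with $t=t_1$, we have $u(z,t_1+\tau)=\big[S_{t_1}u(\cdot+z,\tau)\big](0)$ with $(y,\tau)\in O_\delta$. This is a composition of holomorphic maps. ∎

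Equation (2.3) and the estimate for $\|f^p\|_X$ also show the following. If $u$ is a solution over a convex set $O\ni(0,0)$ and $u_{0,0}\in X$, then $u_{y,\tau}\in X$ for all $(y,\tau)\in O$ with $t>0$.

**Lemma 2.2 (universal bound).** *If $u$ is a holomorphic solution on $\{|z-z_0|<R,\ |\tau-\tau_0|<R^2\}$, then $|u(z_0,\tau_0)|\le C(n,p)R^{-a}$.*

*Proof.* We may assume that $u$ is continuous on the closure. Put $\varrho=\max(|z-z_0|,|\tau-\tau_0|^{1/2})$, and let $A=\max(R-\varrho)^a|u|$. If $A>0$, choose a maximum point and let $d=R-\varrho$ there.

Within parabolic distance $d/2$ of this point we have $|u|\le2^aAd^{-a}$. At the point itself, Cauchy's estimates give
$$A^pd^{-ap}=|u|^p\le|u_\tau|+|\Delta u|\le CAd^{-a-2}.$$
Since $ap=a+2$, we get $A^{p-1}\le C$. ∎

Write $z=(z_1,z')$ and $\xi=(z',\tau)$. When $n=1$, the variables $z'$ are absent.

**Lemma 2.3 (Liouville theorem).** *A holomorphic solution on $\{\operatorname{Im}z_1>0\}\times\mathbb C^n$ is either $0$ or $c(z_1-b)^{-a}$, with $\operatorname{Im}b\le0$ and $c^{p-1}=-a(a+1)$.*

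*Proof.* Lemma 2.2 gives $|U|\le C(\operatorname{Im}z_1)^{-a}$. Hence $U$ is independent of $\xi$, and $U''+U^p=0$. Both $U$ and $U'$ tend to $0$ as $\operatorname{Im}z_1\to\infty$, so $(U')^2=-\frac2{p+1}U^{p+1}$.

If $U$ has a zero, then $U'$ vanishes there too, and $U\equiv0$. Otherwise $U^{p-1}=-a(a+1)W^{-2}$ for a holomorphic $W$, and the first integral becomes $(W')^2=1$. ∎

**Lemma 2.4 (backward uniqueness, see [BT]).** *Let $A$ be self-adjoint and bounded below on a Hilbert space. Let $\phi$ be continuous on $[0,1]$ and $C^1$ on $(0,1)$ with values in $D(A)$. If $\|\phi'+A\phi\|\le C\|\phi\|$ in the Hilbert norm and $\phi(1)=0$, then $\phi\equiv0$.*

*Proof.* Where $\phi\ne0$, the quotient $\Lambda=\langle A\phi,\phi\rangle/\|\phi\|^2$ satisfies $\Lambda'\le C^2/2$, and $(\log\|\phi\|)'\ge-\Lambda-C$. So a nonzero $\phi$ cannot reach zero. ∎

## 3. Touching the lifespan from below

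Call $f\in X$ *exposed* if $T=T(f)<T_\infty(f)$ and $f=u_{0,0}$ for a solution $u$ over a set
$$P=\{|y|,|\sigma|<\delta,\ \ -\delta<t<T+g\cdot y+\gamma\sigma-\kappa(|y|^2+\sigma^2)\},\tag{3.1}$$
where $\delta,\kappa>0$, $\gamma\in\mathbb R$ and $g\in\mathbb R^n\setminus\{0\}$. Note that $P$ is convex.

**Proposition 3.1.** *If $T(f)<L<\infty$, then every neighbourhood of $f$ in $X$ contains an exposed datum with lifespan less than $L$.*

*Proof.* **Step 1. We may assume that $f$ is analytic, that $T(f)<T_\infty(f)$, and that $f$ is nonconstant if $M=\mathbb T^n$.** Replacing $f$ by $S_tf$ with $t$ small gives analyticity and preserves the other conditions. It therefore suffices to arrange the last two.

If $f$ is constant on $\mathbb T^n$, replace it by $f+\varepsilon e^{ix_1}$. The new solution contains only the modes $e^{ikx_1}$ with $k\ge0$. Its mean therefore solves the same ODE as before, so the lifespan does not increase.

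The inequality $T<T_\infty$ needs an argument only when $X=Y$ and $M=\mathbb R^n$. If it cannot be arranged together with $T<L$, then
$$\min(T,L)=\min(T_\infty,L)\quad\text{on an open ball }B\ni f.\tag{3.2}$$
We may assume that $f$ is analytic. Apply Lemma 2.1(c) on a small neighbourhood $O'$ of $(0,t_1)$, with $t_1>0$ small. Then $u^h_{y,\tau}\in B$ for $(y,\tau)\in O'$ and $\|h\|\le\varepsilon$.

For $h\in C_0$, (3.2) shows that $\min(T,L)$ has the same value at $u^h_{y,\tau}$ and at $u_{y,\tau}$. By Lemma 2.1(b), all these $u^h$ extend over one open set containing $\{0\}\times[t_1,T(f))$. By Lemma 2.2, $S_t(f+h)$ is then bounded on each interval $[0,T']$ with $T'<T(f)$, uniformly for $h\in C_0$ with $\|h\|\le\varepsilon$.

Every $h\in Y$ with $\|h\|\le\varepsilon$ is a locally uniform limit of such functions. Parabolic compactness and passage to the limit in Duhamel's formula give $T(f+h)\ge T(f)$. This is false for $h=S_tf-f$ with $t$ small.

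**Step 2. The lifespan function.** Decrease $L$ so that $T(f)<L<T_\infty(f)$. Choose $\delta$ so small that, for $|y|,|\sigma|<\delta$, the datum $u_{y,i\sigma}$ lies in the given neighbourhood, satisfies $T_\infty>L$, and is nonconstant in the periodic case. The function
$$\mathcal T(y,\sigma)=\min\big(L,T(u_{y,i\sigma})\big)$$
is bounded and lower semicontinuous, and $\mathcal T(0,0)<L$.

**Step 3. $\mathcal T$ is not independent of $y$ on $\{|y|<\delta/4,\ |\sigma|<\delta\}$.** Suppose that $\mathcal T=\mathcal T(\sigma)$ there. Minimize $\mathcal T(\sigma)+\varepsilon/(\delta^2-\sigma^2)$ with $\varepsilon$ small. A minimum point $\sigma_*$ satisfies $T_*:=\mathcal T(\sigma_*)<L$, and $\mathcal T(\sigma)\ge T_*-C|\sigma-\sigma_*|$ nearby.

Write $u(z,t)$ for $u(z,t+i\sigma_*)$. Apply Lemma 2.1(b), then Lemma 2.2 with $R^2$ a small multiple of $T_*-t$, and then Cauchy's estimates in a fixed strip. We obtain
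$$|u|+|\nabla u|+|\Delta u|\le C(T_*-t)^{-1/(p-1)}\qquad(|y|<\delta/6,\ t\text{ near }T_*).\tag{3.3}$$
Put $W=(T_*-t)^{1/(p-1)}u$ and $s=-\log(T_*-t)$. For each fixed $z$,
$$\partial_s|W|\le-\frac{|W|}{p-1}+|W|^p+Ce^{-s}.$$
Hence there are $\varepsilon_0,s_0$ with the following property. If $|W(z,s_1)|<\varepsilon_0$ for some $s_1\ge s_0$, then $W(z,s)\to0$ at a rate depending only on $s_1$.

Suppose this happens at one point of the strip. It then happens on an open set. Since $W$ is bounded and holomorphic in $z$, Vitali's theorem gives $W\to0$ locally uniformly. On $\mathbb T^n$ this contradicts (2.1).

On $\mathbb R^n$ we have $T_*<T_\infty$. By (2.2), there is one $s_1\ge s_0$ such that $|W(x,s_1)|<\varepsilon_0$ for all large real $x$. So $W\to0$ uniformly on $\mathbb R^n$, again contradicting (2.1).

There remains the case where $M=\mathbb T^n$ and $|W|\ge\varepsilon_0$ for all $s\ge s_0$. By (3.3),
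$$\partial_t(u^{1-p})=-(p-1)(1+u^{-p}\Delta u)=-(p-1)+O(T_*-t),$$
and $u^{1-p}\to0$ as $t\to T_*$. Therefore $u^{p-1}=\frac1{(p-1)(T_*-t)}+O(1)$. It follows that $\phi=(T_*-t)^{p/(p-1)}\partial_{x_j}u$ satisfies $|\phi_t-\Delta\phi|\le C|\phi|$. By (3.3), $\phi\to0$ as $t\to T_*$. Lemma 2.4 gives $\phi\equiv0$ for every $j$. So the datum is constant, a contradiction.

**Step 4. The contact point.** By Step 3 there are $|y_0|,|y_1|<\delta/4$ and $\sigma_0$ such that $3d:=\mathcal T(y_1,\sigma_0)-\mathcal T(y_0,\sigma_0)>0$. Choose $0<\rho<\delta-|\sigma_0|$ with
$$\mathcal T(y_1,\sigma)>\mathcal T(y_0,\sigma_0)+2d\qquad\text{for }|\sigma-\sigma_0|<\rho.$$
On $\{|y-y_1|<\delta/2,\ |\sigma-\sigma_0|<\rho\}$, minimize $\mathcal T+\varphi$, where
$$\varphi=\frac{\varepsilon}{\delta^2/4-|y-y_1|^2}+\frac{\varepsilon}{\rho^2-(\sigma-\sigma_0)^2}$$
and $\varepsilon$ is so small that $\varphi(y_0,\sigma_0)<d$.

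At a minimum point $(y_*,\sigma_*)$ we have $\mathcal T<\mathcal T(y_0,\sigma_0)+d<L$. In particular $y_*\ne y_1$, so $\nabla_y\varphi(y_*,\sigma_*)\ne0$. Minimality gives
$$T(u_{y,i\sigma})\ge T(u_{y_*,i\sigma_*})+\varphi(y_*,\sigma_*)-\varphi(y,\sigma).$$
By Taylor's formula and Lemma 2.1(b), the datum $u_{y_*,i\sigma_*}$ is exposed, with $(g,\gamma)=-\nabla\varphi(y_*,\sigma_*)$. ∎

## 4. Continuation to the singular hypersurface

Let $Q(z_1)=cz_1^{-a}$, where $c$ is any of the roots of $c^{p-1}=-a(a+1)$. Put
$$D_R=\{\xi:|z_j|<R\ (j\ge2),\ |\tau|<R^2\},\qquad\mathcal K_R=\{|z_1-i|<\tfrac12\}\times D_R,$$
$$\Gamma=\{0<|\zeta|<2,\ -\tfrac\pi8<\arg\zeta<\tfrac{9\pi}8\}.$$
Let $\mathcal A(\Omega)$ denote the Banach space of bounded holomorphic functions on $\Omega$.

**Lemma 4.1.** *There are $R\ge1$ and $\eta,C>0$ with the following properties.*

(a) *If $U$ is a solution on $\mathcal K_R$ with $|U|<\eta$, then there is a holomorphic solution $\tilde U$ on $\{|z_1|<2\}\times D_1$ with $|\tilde U|\le C$ and $\tilde U=U$ on $\mathcal K_1$.*

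(b) *There is a holomorphic map $\Psi$ from the ball of radius $\eta$ about $Q$ in $\mathcal A(\mathcal K_R)$ into $\mathcal A(D_1)$, with $|\Psi(U)|<\frac18$, such that the following holds. If $U$ is a solution in this ball and $\psi=\Psi(U)$, then there is a holomorphic solution $\tilde U$ on $\{\xi\in D_1,\ z_1-\psi(\xi)\in\Gamma\}$ that equals $U$ on $\mathcal K_1$ and satisfies*
$$\tilde U=c\,(z_1-\psi)^{-a}J,\qquad|J-1|\le\tfrac12,\qquad J=(1+\nabla'\psi\cdot\nabla'\psi)^{a/2}+O(|z_1-\psi|).\tag{4.1}$$

*Proof.* (a) Write the equation as $\partial_1^2U=U_\tau-\Delta'U-U^p$. By the Cauchy–Kovalevskaya theorem, Cauchy data on $\{z_1=0\}$ that are bounded by $1$ on $D_1$ give a solution on $\{|z_1|<\rho\}\times D_\rho$. The radius $\rho$ and a bound for the solution depend only on $n$ and $p$. Apply this to $\lambda^aU(ie_1+\lambda z,\lambda^2\tau)$, with $\lambda=3/\rho$, $R\ge\lambda$ and $\eta$ small.

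(b) **The hodograph system.** Put $W=z_1(U/Q)^{-1/a}$, so that $U=cW^{-a}$ and $|W-z_1|\le C\eta$. For $|w-i|<\frac14$, the equation $W(z_1,\xi)=w$ has a unique root $z_1=Z(w,\xi)$ near $w$, and $|Z-w|\le C\eta$. The root depends holomorphically on $(w,\xi,U)$. Define
$$\theta=\nabla'Z,\qquad\beta=Z_\tau,\qquad N=\frac{1+\theta\cdot\theta}{Z_w^2},\qquad F=\Big(\frac{1+\theta\cdot\theta}N\Big)^{1/2}=Z_w.$$
The chain rule gives
$$\nabla W=\frac{(1,-\theta)}F,\qquad W_\tau=-\frac\beta F,\qquad\nabla W\cdot\nabla W=N,\qquad\Delta W=\tfrac12N_w-\nabla'\cdot\frac\theta F.$$
The derivatives on the right of the last identity are taken in the variables $(w,\xi)$.

Equation (1.1) is equivalent to $W(\Delta W-W_\tau)=(a+1)(\nabla W\cdot\nabla W-1)$. Put $\nu=2(a+1)>2$. If $U$ is a solution, we obtain
$$N_w=\frac\nu w(N-1)+2\nabla'\cdot\frac\theta F-\frac{2\beta}F,\qquad\theta_w=\nabla'F,\qquad\beta_w=F_\tau.\tag{4.2}$$

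For $0<\varepsilon<1$, set $\hat\xi=(\varepsilon z',\varepsilon^2\tau)$ and $V=(N-1,\theta,\beta/\varepsilon)$. Then (4.2) takes the form
$$V_w=\frac\nu wEV+\varepsilon\,\mathcal F(V),\qquad\mathcal F(V)=A_0(V)+\sum_{j=1}^n\partial_{\hat\xi_j}A_j(V).\tag{4.3}$$
Here $E=\operatorname{diag}(1,0,\dots,0)$. The maps $A_j$ are holomorphic near $0$, vanish at $0$, and do not depend on $\varepsilon$.

Take $R\ge7/\varepsilon$. For every $U$ in the ball, whether or not it is a solution, the datum $V^0=V|_{w=i}$ satisfies $|V^0|+|\nabla_{\hat\xi}V^0|\le C_\varepsilon\eta$ on $\{|\hat\xi|_\infty<6\}$.

**Solving up to $w=0$.** The sector
$$\Gamma^*=\{0<|w|<3,\ -\tfrac\pi4<\arg w<\tfrac{5\pi}4\}$$
is star-shaped with respect to $i$. The angle between $i$ and any $w\in\Gamma^*$ is at most $3\pi/4$. Hence, on the segment $w'=(1-s)i+sw$, $0\le s\le1$,
$$|w'|\ge c_0(1-s+|w|).\tag{4.4}$$
Let $d(w,\hat\xi)=6-|\hat\xi|_\infty-|w-i|$. For holomorphic functions on $\{w\in\Gamma^*,\ d>0\}$, use the norm
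$$[V]=\sup\big(|V|+d^{1/2}|\nabla_{\hat\xi}V|\big).$$
We solve (4.3) in the integral form
$$V(w)=(w/i)^{\nu E}V^0+\varepsilon\int_i^w(w/w')^{\nu E}\mathcal F(V)(w')\,dw',\tag{4.5}$$
integrating along the segment. The matrices $(w/w')^{\nu E}$ are bounded, by (4.4).

If a holomorphic function $G$ satisfies $|G|\le d^{-1/2}$, Cauchy's estimate gives $|\nabla_{\hat\xi}G|\le Cd^{-3/2}$. Along the segment, $d(w',\hat\xi)=d(w,\hat\xi)+|w-w'|$. Consequently
$$\Big[\int_i^w(w/w')^{\nu E}G\,dw'\Big]\le C.$$
On a fixed small ball we also have $|\mathcal F(V)-\mathcal F(\tilde V)|\le Cd^{-1/2}[V-\tilde V]$.

Fix $\varepsilon$ small, and then take $\eta$ small. The right side of (4.5) is a contraction. Its fixed point satisfies $[V]\le C\eta$ and depends holomorphically on $V^0$.

**Returning to $z_1$.** From now on $N,\theta,F$ refer to the fixed point. Restrict it to $\Gamma^*\times D_1$. There $d>1$, so $\mathcal F(V)$ is bounded. By (4.4) and (4.5),
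$$|N-1|\le C|w|^\nu+C\int_0^1\frac{|w|^\nu\,ds}{(1-s+|w|)^\nu}\le C|w|.$$
Define
$$\tilde Z(w,\xi)=Z(i,\xi)+\int_i^wF\,dw',\qquad\Psi(U)(\xi)=\psi(\xi)=\lim_{w\to0}\tilde Z(w,\xi).$$
The limit exists uniformly because $|F-1|\le C\eta$. Thus $\Psi$ is holomorphic and $|\psi|\le C\eta$.

The equation for $\theta$ gives $\theta=\nabla'\tilde Z$. Since $\theta_w$ is bounded, $\theta=\nabla'\psi+O(|w|)$. Integrating $F$ along the ray from $0$ to $w$, we find
$$\frac{\tilde Z-\psi}w=1+O(\eta),\qquad\frac{\tilde Z-\psi}w=(1+\nabla'\psi\cdot\nabla'\psi)^{1/2}+O(|w|).\tag{4.6}$$
If $\zeta=z_1-\psi(\xi)\in\Gamma$, the disc $|w-\zeta|\le|\zeta|/4$ lies in $\Gamma^*$. By Rouché's theorem it contains exactly one root $w=\tilde W(z_1,\xi)$ of $\tilde Z(w,\xi)=z_1$. The function $\tilde U=c\tilde W^{-a}$ is holomorphic, and (4.6) gives (4.1).

Finally, suppose that $U$ is a solution. System (4.3) determines all Taylor coefficients at $w=i$, so $\tilde Z=Z$ near $w=i$. Thus $\tilde U=U$ near $z_1=i$, and hence on $\mathcal K_1$. By the identity theorem, $\tilde U$ is a solution. ∎

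**Remark 4.2 (uniqueness of the singular point).** For $j=1,2$, let $G_j$ be holomorphic on $b_j+r_j\Gamma$, with $|G_j|\to\infty$ at $b_j$. Suppose that $|b_1-b_2|<\min(r_1,r_2)$, and that $G_1=G_2$ near a point common to the half-discs $\{|z_1-b_j|<2r_j,\ \operatorname{Im}(z_1-b_j)>0\}$. Then $b_1=b_2$.

Indeed, the functions agree on the convex intersection of the half-discs. If $b_1\ne b_2$ and, say, $\operatorname{Im}b_1\ge\operatorname{Im}b_2$, then $G_2$ is holomorphic at $b_1$, whereas $|G_1(b_1+is)|\to\infty$ as $s\downarrow0$.

In particular, for small real $\varepsilon$, the solutions $Q(z_1+\varepsilon)$ and $Q(z_1\cos\varepsilon+z_k\sin\varepsilon)$ have $\Psi=-\varepsilon$ and $\Psi=-z_k\tan\varepsilon$. Differentiating at $\varepsilon=0$ gives
$$d\Psi(Q)[Q']=-1,\qquad d\Psi(Q)[z_kQ']=-z_k\quad(2\le k\le n).\tag{4.7}$$

## 5. Solutions near an exposed datum

In §§5–6, $f$ is exposed, $T=T(f)$, and $u$ is its solution over the set $P$ of (3.1). Let $\Sigma\subset M$ be the set of blowup points.

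After an orthogonal change of coordinates, $g=|g|e_1$. In the periodic case this only moves the lattice. If $X=H^m_+$, no reflection is needed. Indeed, if $g$ were negative, then $u_{y,t}$ would stay bounded up to time $T$ for some $y<0$, and so would its Poisson integral $u_{0,t}$.

For real $x$, put
$$U^{x,r}(z,\tau)=r^au(x+rz,\,T+r^2\tau).$$
As $r\to0$, the rescaled sets $P$ eventually contain each compact subset of $\{y_1>0\}$. Over such a compact set, Lemma 2.2 bounds $U^{x,r}$ uniformly in $x$ and in small $r$. By Montel's theorem the family is normal, and Lemma 2.3 lists its possible limits.

For small $r$, call $(x,r)$ a *regular chart* if $\|U^{x,r}\|_{\mathcal A(\mathcal K_R)}<\eta$. Call it a *singular chart* if $\|U^{x,r}-Q\|_{\mathcal A(\mathcal K_R)}<\eta$ for some choice of $c$.

By Lemma 2.1(c), the same inequality holds for the rescaling $U^{x,r}_h$ of $u^h$ when $h\in Y$ is small. Lemma 4.1, scaled back, then gives a local continuation $\tilde u^h$. In a singular chart it has the form (4.1), with
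$$\psi(z',\tau,h)=x_1+r\,\Psi(U^{x,r}_h)\Big(\frac{z'-x'}r,\frac{\tau-T}{r^2}\Big).\tag{5.1}$$

**Lemma 5.1.** *The set $\Sigma$ is compact and nonempty. Every $x\notin\Sigma$ is the centre of a regular chart. If $M=\mathbb R^n$, there is one radius $r$ with $\|U^{x,r}\|_{\mathcal A(\mathcal K_R)}<\eta/2$ for all large $|x|$.*

*If $x\in\Sigma$, then $U^{x,r}\to Q$ as $r\to0$ for some choice of $c$, and $x$ is the centre of a singular chart in which*
$$\psi=x_1,\qquad\nabla'\psi=0,\qquad\operatorname{Im}\psi_\tau=1/|g|\qquad\text{at }(x',T,0).\tag{5.2}$$

*Proof.* Take $h=0$. For $\xi$ near $(x',T)$, the set of $z_1$ for which $(z_1,\xi)$ lies over $P$ is a horizontal strip. Its upper edge stays at a positive height, and we only use $r$ much smaller than this height. Its lower edge is $y_1=\alpha(\xi)$, where $\alpha$ is smooth and
$$\alpha(\xi)=\frac{t-T-\gamma\sigma}{|g|}+O(|y'|^2+|\tau-T|^2).$$

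Intersect the strip with the disc $|z_1-x_1|<2r$ in a regular chart, or with the upper half-disc of radius $2r$ about $\psi(\xi)$ in a singular chart. The intersection is convex and contains $x_1+ir$, so $\tilde u=u$ on it. Hence the centre of a regular chart is not a blowup point. In a singular chart, $\psi(\xi)$ cannot lie inside the strip, so
$$\operatorname{Im}\psi(\xi)\le\alpha(\xi).\tag{5.3}$$

If $0$ is a subsequential limit of $U^{x,r}$, then $x$ is the centre of a regular chart. Suppose it is not. Then $U^{x,r_k}\to c(z_1-b)^{-a}$ along some sequence $r_k\to0$, and $U^{x,\Lambda r_k}\to c(z_1-b/\Lambda)^{-a}$. Taking $\Lambda$ large gives a singular chart centred at $x$.

If $\psi(x',T)\ne x_1$, then $x_1-\psi(x',T)\in r\Gamma$ by (5.3). The function $\tilde u$ is then holomorphic near $(x,T)$, and the rescalings tend to $0$. This was excluded, so $\psi(x',T)=x_1$.

Equality therefore holds in (5.3) at $(x',T)$, and the differentials of the two sides agree there. This gives $\nabla'\psi=0$ and $\psi_\tau=(i-\gamma)/|g|$, which proves (5.2). Now (4.1) shows that $x\in\Sigma$ and that $U^{x,r}\to Q$.

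Let $M=\mathbb R^n$. For $(y,\tau)\in P$ near $(0,T)$ we have $u_{y,\tau}=S_tu_{y,i\sigma}$, so $\|u_{y,\tau}\|_*\le C$ by (2.2). Fix a small $r$ with $r^a(C+1)<\eta/2$. The functions $u_{y,\tau}$ involved in charts of radius $r$ form a relatively compact subset of $Y$. Hence $\|U^{x,r}\|_{\mathcal A(\mathcal K_R)}<\eta/2$ for all large $|x|$.

It follows that $\Sigma$ is compact. If it were empty, regular charts with finitely many radii would show that $u$ is bounded up to time $T$. ∎

**Proposition 5.2.** *There are finitely many singular charts, with functions $\psi_j$, and closed boxes $\mathcal N_j=I_j\times B_j\subset\mathbb R\times\mathbb R^{n-1}$ whose interiors cover $\Sigma$, such that the following holds for all small $h\in Y$.*

(a) *For $x'\in B_j$ and $t$ in a fixed interval about $T$, we have $\operatorname{Im}\partial_\tau\psi_j>0$. The equation $\operatorname{Im}\psi_j(x',t,h)=0$ has a unique root $t=\Theta_j(x',h)$ in this interval, and $\Theta_j$ is real-analytic.*

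(b) *The lifespan $T(f+h)$ equals $T^h:=\min_j\min_{B_j}\Theta_j(\cdot,h)$.*

(c) *The solution $S_t(f+h)$ is bounded on $[0,T^h)$ outside the interiors of the boxes. In $\mathcal N_j$, for $t<T^h$ close to $T^h$, it has the form (4.1) with $\psi=\psi_j(x',t,h)$.*

*Proof.* At each $x\in\Sigma$ take the chart $(x,r)$ of Lemma 5.1. Let $I=[x_1-r/4,x_1+r/4]$. By (5.2), we can choose a short time interval about $T$, and then a small closed ball $B$ about $x'$, so that $\operatorname{Im}\psi_\tau>0$ and $\operatorname{Im}\psi$ has opposite signs at the two ends of the interval. These properties persist for small $h$, and the implicit function theorem gives (a).

Choose finitely many of these boxes whose interiors cover $\Sigma$. By (5.3), $\Theta_j(\cdot,0)\ge T$, with equality at the centres. So $T^0=T$, and $T^h$ is continuous in $h$.

Cover the rest of $M$ by boxes of half-width $r/4$ belonging to regular charts. By Lemma 5.1 we need only finitely many radii, and one smallness condition on $h$ serves for all charts. Take $\varepsilon>0$ smaller than the half-length of each time interval involved. Take $h$ so small that $|T^h-T|<\varepsilon/2$.

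Each local continuation $\tilde u^h$ is a real-analytic solution on its box for $T-\varepsilon\le t<T^h$. In a singular chart this holds because $\operatorname{Im}\psi_j<0$ there. The continuations are uniformly bounded for $t\le T'<T^h$.

For $T-\varepsilon\le t\le T-\varepsilon/2$, consider the vertical segments from $x$ to $x+ire_1$, where $x$ is in a box whose chart has radius $r$. They lie over a fixed compact subset of $P\cap\{t>0\}$, where $u^h$ is defined for small $h$. They also lie in the domain of $\tilde u^h$, and $\tilde u^h=u^h$ near their upper ends. Hence every local continuation equals $S_t(f+h)$ at these times.

By analyticity in $t$, the continuations agree on overlaps for all $t<T^h$. They therefore extend $S_t(f+h)$ up to time $T^h$, and (c) holds.

If $\Theta_j(x',h)=T^h$, then $\psi_j(x',T^h,h)$ is real and belongs to $I_j$. By (4.1) the solution blows up at the corresponding point. This proves (b). ∎

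The blowup set of $f+h$ is thus
$$\Sigma(h)=\bigcup_j\big\{(\psi_j(x',T^h,h),x'):\ x'\in B_j,\ \Theta_j(x',h)=T^h\big\}.\tag{5.4}$$
Each of its points is interior to some $\mathcal N_j$, and belongs to the $j$-th set in (5.4) for every such $j$. By continuity of $\psi_j$ and $\Theta_j$, the set $\Sigma(h)$ is upper semicontinuous in $h$.

## 6. Moving the singular hypersurface

Let $\mathcal H=H^{k_0}(M)$, or $H^{k_0}_+(M)$ if $X=H^m_+$, where the integer $k_0$ is so large that $\mathcal H\subset X$. Let $\dot\psi_j[h]$ be the derivative of $\psi_j$ at $h=0$ in the direction $h$. It is complex-linear in $h$.

**Lemma 6.1.** *Let $x\in\Sigma\cap\operatorname{int}\mathcal N_j$.*

(a) *The map $h\mapsto(\dot\psi_j[h],\nabla'\dot\psi_j[h])(x',T)$ sends $\mathcal H$ onto $\mathbb C^n$.*

(b) *If $\tilde x\in\Sigma\cap\operatorname{int}\mathcal N_l$ and $\tilde x\ne x$ in $M$, then $h\mapsto(\dot\psi_j[h](x',T),\dot\psi_l[h](\tilde x',T))$ sends $\mathcal H$ onto $\mathbb C^2$.*

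*Proof.* Let $v$ be the derivative of $u^h$ at $0$ in the direction $h$. It solves $v_\tau=\Delta v+pu^{p-1}v$ over $P\cap\{t>0\}$, with datum $h$. Put $V^{x,r}(z,\tau)=r^av(x+rz,T+r^2\tau)$.

**Step 1. A formula at small scales.** For small $r$, the pair $(x,r)$ is a singular chart. We claim that its function (5.1) agrees with $\psi_j$ near $(x',T,0)$.

Let $r_j$ be the radius of the $j$-th chart. We have $\psi_j(x',T,0)=x_1$. At time $T$, the segment from $x+ire_1$ to $x+ir_je_1$ therefore lies over $P$ and in the domain of the $j$-th continuation. For nearby $\xi$ and small $h$, both continuations thus equal $u^h$ near $z_1=x_1+ir$. Remark 4.2 proves the claim.

Differentiating (5.1), we obtain, for $(z',\tau)$ near $0$,
$$r^{-1}\dot\psi_j[h](x'+rz',T+r^2\tau)=d\Psi(U^{x,r})[V^{x,r}](z',\tau).\tag{6.1}$$
The same formula holds at $\tilde x$.

**Step 2. Dense range.** Let $(y,t)\in P$, with $t>0$ real. Then the map $h\mapsto v_{y,t}$ has dense range in $\mathcal H$.

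Indeed, by linearizing (2.3), this map is the time-one evolution operator of $V_s=-AV+B(s)V$. Here $A=-t\Delta-iy\cdot\nabla$ is self-adjoint and bounded below. The operator $B(s)$ is multiplication by $tp\,u_{sy,st}^{p-1}$. It is bounded on $\mathcal H$ and smooth in $s$. It preserves positive spectrum when $X=H^m_+$, since $u_{sy,st}\in X$.

Lemma 2.4, applied to the adjoint equation with time reversed, shows that the adjoint of the evolution operator is injective. So the range is dense.

**Step 3. Choice of $h$.** Let $V_*$ be $Q'(z_1)$, or $z_kQ'(z_1)$ with $k\ge2$. It is a stationary solution of the equation linearized at $Q$. Choose $\chi\in C_c^\infty(\mathbb R^n)$ equal to $1$ near $0$, and put
$$\varphi_r(\zeta)=\chi(r^{1/2}\zeta)\,V_*(\zeta+ie_1),\qquad\zeta\in\mathbb R^n.$$
If $X=H^m_+$, omit the cutoff; the function $Q'(\zeta+i)$ is integrable and has positive spectrum. If $M=\mathbb T^n$, sum $\varphi_r$ over the rescaled period lattice.

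In all cases $r^{-a}\varphi_r((\cdot-x)/r)\in\mathcal H$. As $r\to0$,
$$\varphi_r\to V_*(\cdot+ie_1),\qquad\varphi_r\big(\cdot+(\tilde x-x)/r\big)\to0$$
locally uniformly, and both families are bounded by $C(1+|\zeta|)$.

Let $R_1=R^2+1$. By Step 2 we can choose $h=h_r\in\mathcal H$ such that
$$\|V^{x,r}(\cdot+ie_1,-R_1)-\varphi_r\|\le r.$$
The potentials $p(U^{x,r})^{p-1}$ are uniformly bounded over compact subsets of $\{y_1>0\}$. Apply the linearized form of (2.3) along segments starting at $(y,\tau)=(e_1,-R_1)$. The Gaussian kernels have bounded first moments, so Gronwall's lemma gives
$$|V^{x,r}(z,\tau)|\le C(1+|z|)$$
over each compact subset of $\{y_1>0,\ t>-R_1\}$, uniformly in small $r$.

Consider any locally uniform subsequential limit. On the slice where $y=e_1$ and $\tau$ is real, it satisfies Duhamel's formula with potential $pQ^{p-1}$ and datum $V_*$. Solutions of linear growth are unique, so the limit equals $V_*$ on this slice. By the identity theorem it equals $V_*$ everywhere. Thus $V^{x,r}\to V_*$ in $\mathcal A(\mathcal K_R)$. In the same way $V^{\tilde x,r}\to0$.

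By (6.1), (4.7) and the continuity of $d\Psi$, the vectors
$$\big(r^{-1}\dot\psi_j[h_r],\ \nabla'\dot\psi_j[h_r]\big)(x',T)$$
converge to the negatives of the standard basis vectors as $V_*$ runs through its $n$ choices. This proves (a).

For $V_*=Q'$, the pair in (b), evaluated at $h_r/r$, tends to $(-1,0)$. Exchanging $x$ and $\tilde x$ gives $(0,-1)$. This proves (b). ∎

## 7. Proof of Theorem 1.2

Let $f$ be exposed. We show that arbitrarily close to $f$ in $X$ there is a datum with a whole $Y$-neighbourhood of polar blowup.

**One nondegenerate blowup point.** Let $\ell_j(x',h)=d_h\Theta_j(x',h)$, regarded as a real-linear functional on $\mathcal H$. Implicit differentiation gives
$$\ell_j(x',0)=-\frac{\operatorname{Im}\dot\psi_j}{\operatorname{Im}\partial_\tau\psi_j}\quad\text{evaluated at }(x',\Theta_j(x',0)).$$
At $x\in\Sigma\cap\operatorname{int}\mathcal N_j$ we have $\nabla'\Theta_j=0$. Hence, for real $\zeta\ne0$, the functional $\zeta\cdot\nabla'\ell_j(x',0)$ is the imaginary part of $c_1\,\zeta\cdot\nabla'\dot\psi_j+c_2\dot\psi_j$, where $c_1\neq0$ and $c_2$ are real. A nonzero complex-linear functional has nonzero imaginary part. Lemma 6.1 therefore gives two facts:

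- (i) The derivative $\nabla'\ell_j(x',0)$ is injective at every $x\in\Sigma\cap\operatorname{int}\mathcal N_j$.
- (ii) We have $\ell_j(x',0)\ne\ell_l(\tilde x',0)$ for distinct points $x\in\Sigma\cap\operatorname{int}\mathcal N_j$ and $\tilde x\in\Sigma\cap\operatorname{int}\mathcal N_l$.

The function $h\mapsto T^h$ is continuous near $0$ in $\mathcal H$. A lower semicontinuous function on a real Hilbert space has a proximal subgradient on a dense subset of its domain [CLSW, Chapter 1, Theorem 3.1]. This means that there are $h_k\to0$ in $\mathcal H$, continuous real-linear functionals $\lambda_k$ and constants $C_k$ such that
$$T^h\ge T^{h_k}+\lambda_k(h-h_k)-C_k\|h-h_k\|_{\mathcal H}^2\qquad\text{for }h\text{ near }h_k.$$
If $x_k\in\Sigma(h_k)\cap\operatorname{int}\mathcal N_j$, then the smooth function
$$\Theta_j(x',h)-T^{h_k}-\lambda_k(h-h_k)+C_k\|h-h_k\|^2_{\mathcal H}\tag{7.1}$$
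is nonnegative near $(x_k',h_k)$ and vanishes there. In particular $\ell_j(x_k',h_k)=\lambda_k$.

Suppose that, for infinitely many $k$, the set $\Sigma(h_k)$ contains two points $x_k\ne\tilde x_k$. Along a subsequence they converge to points $x,\tilde x\in\Sigma$. The corresponding functionals $\ell$ both equal $\lambda_k$, so (ii) forces $x=\tilde x$.

Both sequences then lie eventually in the interior of one box $\mathcal N_j$. By (i), the map $\ell_j(\cdot,h)$ is injective on a fixed neighbourhood of $x'$ for all small $h$. So $x_k'=\tilde x_k'$, and (5.4) gives $x_k=\tilde x_k$. This is a contradiction.

Hence $\Sigma(h_k)=\{x_k\}$ for large $k$. Pass to a subsequence with $x_k\to x\in\Sigma\cap\operatorname{int}\mathcal N_j$. The Hessian of (7.1) at $(x_k',h_k)$ is nonnegative. If its quadratic form vanishes on a vector $(\zeta,0)$, that vector lies in its kernel, so $\zeta\cdot\nabla'\ell_j(x_k',h_k)=0$. For large $k$, (i) forces $\zeta=0$. Thus $\nabla'^2\Theta_j(x_k',h_k)$ is positive definite.

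**Stability.** Fix such a $k$, and let $h$ be close to $h_k$ in $Y$. By upper semicontinuity, all points of $\Sigma(h)$ are close to $x_k$. Their $x'$-coordinates are critical points of $\Theta_j(\cdot,h)$. By the implicit function theorem there is exactly one such critical point. It has a positive definite Hessian and depends real-analytically on $h$.

Thus $f+h$ has a single blowup point $x_*$, and both $x_*$ and $T^h$ are real-analytic in $h$. By Proposition 5.2(c), the solution is bounded away from $x_*$.

**The profile.** Write $T$ for $T^h$ and $\psi$ for $\psi_j(\cdot,h)$. All derivatives below are evaluated at $(x_*',T)$. Differentiating $\operatorname{Im}\psi(x',\Theta_j(x',h))=0$ shows that $\theta=\nabla'\psi$ is real, and that
$$\operatorname{Im}\nabla'^2\psi=-(\operatorname{Im}\psi_\tau)\,\nabla'^2\Theta_j$$
is negative definite. Put
$$G=\sqrt{1+|\theta|^2},\qquad e=\frac{(1,-\theta)}G,\qquad\mu=\frac{\psi_\tau}G,\qquad q(\zeta)=-\frac{\zeta'\cdot(\nabla'^2\psi)\zeta'}{2G}\quad(\zeta\in e^\perp).$$
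Then $\operatorname{Im}\mu>0$. The map $\zeta\mapsto\zeta'$ is injective on $e^\perp$, so $\operatorname{Im}q$ is positive definite.

Let $d=x-x_*$, and let $\Phi$ be the bracket in (1.2). Taking first the imaginary part and then the real part gives, for small $d$,
$$|\Phi|\ge c_0\big(|e\cdot d|+|d|^2+T-t\big).$$
Taylor's formula now yields
$$\frac{x_1-\psi(x',t)}G=\Phi+O\big(|d||e\cdot d|+|d|^3+|d|(T-t)+(T-t)^2\big)=\Phi\,\big(1+O(|d|+T-t)\big).$$
In (4.1) we have $J=G^a+O(|d|+T-t)$. This proves (1.2).

**Conclusion.** Let $\mathcal G$ be the intersection of $X$ with the union of all the $Y$-neighbourhoods just constructed, as $f$ ranges over the exposed data. Then assertions 1 and 2 hold.

Every exposed datum is a limit in $X$ of elements of $\mathcal G$, and the lifespans converge by Proposition 5.2(b). Given $f\in\mathcal B$, apply Proposition 3.1 with $L=T(f)+\varepsilon$. We obtain elements of $\mathcal G$ arbitrarily close to $f$ with lifespan less than $T(f)+\varepsilon$. Lower semicontinuity of $T$ gives the corresponding lower bound. This proves assertion 3. ∎
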